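\documentclass[10pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,mathtools,enumitem,tikz-cd}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\newtheorem{acor}[athm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
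\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\sG}{\mathbf{G}}
\newcommand{\sK}{\mathbf{K}}
\newcommand{\MT}{\mathbf{MT}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Germ}{\mathrm{Germ}}
\newcommand{\Ends}{\mathrm{Ends}}
\newcommand{\Cob}{\mathrm{Cob}}
\newcommand{\Path}{\mathrm{Path}}
\newcommand{\Tr}{\mathrm{Tr}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\sm}{\smallsetminus}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{A Madsen--Weiss theorem for big mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the integral homology of the mapping class group, regarded as a discrete group, of every stable surface of infinite genus whose ends are punctures or of Cantor type. The answer is given in terms of the Madsen--Tillmann spectrum and the topology of the \emph{poset of types of ends}, and every connective delooping of the Madsen--Weiss space occurs. The proof rests on a description of the homology in terms of \emph{germs at infinity}, which is valid for all surfaces of infinite genus. For the Loch Ness monster surface, we show that the stable homology embeds in the homology of the mapping class group with a shift of one degree.
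\end{abstract}
\maketitle

\section*{Introduction}

The homology of the mapping class group of a compact, connected, oriented surface is independent of the surface in a range of degrees that grows with the genus \cite{Har85}, and this stable homology was determined by Madsen and Weiss. For a surface $S$ of infinite genus, their theorem may be read as a statement about the subgroup $\Map_c(S)$ of compactly-supported classes in the big mapping class group $\Map(S)$.

\begin{thm*}[\cite{Har85,MW07}]
If $S$ has infinite genus and no punctures, there is a homology equivalence $B\Map_c(S) \to \Omega^\infty_0 MTSO(2)$. In particular, $H^*(\Map_c(S);\bQ)$ is the polynomial algebra on the Miller--Morita--Mumford classes $\kappa_1,\kappa_2,\ldots$.
\end{thm*}

A basic problem is to find a counterpart of this theorem for the whole group $\Map(S)$, which we always regard as a discrete group. The literature gives little sign that there is one. The complete calculations available are those of Palmer and Wu \cite{PW24a}, in which the homology is that of a point or of $\mathbb{CP}^\infty$. For many other surfaces the homology is uncountable \cite{Dom22,PW24b}. Moreover, Palmer and Wu \cite{PW25} proved that, in infinite genus and with field coefficients, every class of positive degree supported on a compact subsurface vanishes in the homology of $\Map(S)$.

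We show that there is such a theorem nonetheless: the stable homology reappears in higher degrees. To state the simplest case, recall that the \emph{binary tree surface} $\Tr(Z)$ of a connected surface $Z$ without boundary is obtained by placing a copy of $Z$ at each vertex of the infinite rooted binary tree and taking connected sums along the edges. For example, $\Tr(T^2)$ is the blooming Cantor tree surface.

\begin{athm}
\label{main-example}
Let $S = \Tr(T^2) \,\#\, \Tr(T^2 \sm pt)$. There is an integral homology equivalence
\[
B\Map(S) \longrightarrow \Omega^{\infty-1} MTSO(2).
\]
In particular, $H^*(\Map(S);\bQ)$ is an exterior algebra with one generator in each odd degree.
\end{athm}

Thus $\Map(S)$ has the homology of the two-dimensional cobordism category \cite{GMTW09}. The generator of degree $2i+1$ is a delooping of $\kappa_i$. The one of degree $1$ counts the handles moved from one summand of $S$ to the other.

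\subsection*{The general formula.}

Let $S$ be a connected surface of infinite genus with compact, possibly empty, boundary. The answer in general involves the following notions of Mann and Rafi \cite{MR23}. Two clopen subsets of end-spaces are \emph{isomorphic} if there is a homeomorphism between them that matches up their non-planar ends.

\begin{defn}[\emph{Types}]
\label{def:types}
Two ends $x,y$ have the same \emph{type} if there is an isomorphism between clopen neighbourhoods of them taking $x$ to $y$. Write $P$ for the set of types of ends of $S$. Set $s \leq t$ if every neighbourhood of an end of type $t$ contains an end of type $s$; this is a partial order by \cite[Theorem 1.2]{MR24}. We call $t$ a \emph{Cantor type} if an end of type $t$ is a limit of other ends of type $t$, and a \emph{discrete type} otherwise.
\end{defn}

\begin{defn}[\emph{Stability}]
An end $x$, or its type, is \emph{stable} if $x$ has a clopen neighbourhood $U$ such that every neighbourhood of $x$ contains a clopen set isomorphic to $U$. Such a set $U$ is a \emph{stable neighbourhood} of $x$. A surface is \emph{stable} if all of its ends are stable.
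\end{defn}

\begin{notation}
We write $P_{np} \subseteq P$ for the poset of non-planar types and $p$ for the type of a puncture, i.e.~an isolated planar end. Thus $P_{>p}$ consists of the types accumulated by punctures. The geometric realisation of a poset $Q$ is denoted by $|Q|$ and the unreduced suspension of a space $X$ by $X^\diamond$. We write $\MT$ for the connective cover of the spectrum $MTSO(2)$ and set $\CP = \Sigma^\infty \mathbb{CP}^\infty_+$.
\end{notation}

A map is \emph{acyclic} if it induces isomorphisms on homology with all local coefficients. Our main result is the following.

\begin{athm}
\label{main-formula}
Let $S$ be a stable surface of infinite genus, each of whose ends is a puncture or of Cantor type. If $S$ has no punctures or infinitely many punctures, there is an acyclic map
\begin{equation}
\label{eq:main}
B\Map(S) \longrightarrow \Omega^\infty \bigl( \MT \wedge |P_{np}|^\diamond \bigr) \times \Omega^\infty \bigl( \CP \wedge |P_{>p}|^\diamond \bigr),
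\end{equation}
where the second factor is omitted if there are no punctures. The same holds if $S$ also has finitely many discrete types $t \neq p$, provided that $|P_{>t}|$ has the homology of a point for each of them.
\end{athm}

In other words, the right-hand side of \eqref{eq:main} is the plus-construction $B\Map(S)^+$. If $S$ has a finite number $n>0$ of punctures, the second factor is replaced by $B(SO(2) \wr \mathfrak{S}_n)$; see Proposition \ref{prop:finite-punctures}. Some examples are listed in Table \ref{tab:examples}.

{\def\arraystretch{1.3}
\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
$S$ & $|P_{np}|$ & $|P_{>p}|$ & $B\Map(S)^+$ \\
\hline
$\Tr(T^2)$ & one point & no punctures & contractible \\
$\Tr(T^2) \,\#\, \Tr(T^2 \sm \text{Cantor set})$ & two points & no punctures & $\Omega^{\infty-1}MTSO(2)$ \\
$\Tr(T^2) \,\#\, \Tr(T^2 \sm pt)$ & two points & one point & $\Omega^{\infty-1}MTSO(2)$ \\
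$\Tr(T^2 \sm pt) \,\#\, \Tr(\bR^2)$ & one point & two points & $\Omega^{\infty-1}\Sigma^\infty\mathbb{CP}^\infty_+$ \\
\hline
\end{tabular}
\caption{Four instances of Theorem \ref{main-formula}.}
\label{tab:examples}
\end{table}
}

The first part of the following corollary is the analogue of the Mumford conjecture in this setting.

\begin{acor}
\label{main-corollary}
Let $S$ be as in Theorem \ref{main-formula} and set $V_j = \widetilde{H}_j(|P_{np}|;\bZ) \oplus \widetilde{H}_j(|P_{>p}|;\bZ)$ for $j \geq 0$.
\begin{enumerate}[nosep,label=\textup{(\arabic*)}]
\item $H_*(\Map(S);\bQ)$ is the free graded-commutative algebra on one copy of $V_j \otimes \bQ$ in degree $2i+j+1$ for each $i,j \geq 0$. If $P$ is finite, the ring $H^*(\Map(S);\bQ)$ is free graded-commutative on the duals of these spaces.
\item $\Map(S)$ is acyclic if and only if every $V_j$ vanishes. Otherwise its first non-zero reduced integral homology group is $H_{j+1}(\Map(S)) \cong V_j$, where $j$ is least with $V_j \neq 0$.
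\end{enumerate}
\end{acor}

In particular the abelianisation of $\Map(S)$ is $V_0$; its finite generation was proven under related hypotheses in \cite{FPR22}. Every finite homotopy type occurs in the first factor of \eqref{eq:main}:

\begin{athm}
\label{main-realisation}
For every non-empty finite simplicial complex $X$ there is a surface $S$ with $B\Map(S)^+ \simeq \Omega^\infty(\MT \wedge X^\diamond)$. In particular, for each $k \geq 1$, the delooping $\Omega^\infty \Sigma^k \MT$ of the Madsen--Weiss space has the homology of a big mapping class group.
\end{athm}

\subsection*{Results for arbitrary end-spaces.}

We deduce Theorem \ref{main-formula} from a result that does not require $S$ to be stable. Write $\Germ(S)$ for the simplicial group of germs at infinity of homeomorphisms of $S$ (Definition \ref{def:germs}). Call a subset $O \subseteq P$ \emph{open} if the ends with type in $O$ form an open subset of $\Ends(S)$.

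\begin{athm}
\label{main-general}
Let $S$ be any connected surface of infinite genus.
\begin{enumerate}[nosep,label=\textup{(\arabic*)}]
\item\label{general-1} There is an acyclic map from $B\Map(S)$ to the homotopy fibre of a natural map
\[
\partial \colon B\Germ(S) \longrightarrow \Omega^{\infty-1}MTSO(2).
\]
\item\label{general-2} The connective spectra $\sK(O)$, defined for open $O \subseteq P$ in Definition \ref{def:spectra}, satisfy $\sK(\varnothing) = \MT$ and commute with directed unions. Moreover $\sK(O_1 \cup O_2)$ is the homotopy pushout of $\sK(O_1) \leftarrow \sK(O_1 \cap O_2) \to \sK(O_2)$.
\item\label{general-3} If every type of $S$ is less than or equal to a stable Cantor type, there is an acyclic map $B\Map(S) \to \Omega^\infty \sK(P)$.
\end{enumerate}
\end{athm}

The hypothesis of part \ref{general-3} holds for every finite connected sum of binary tree surfaces $\Tr(Z_i)$, whatever the surfaces $Z_i$ are. Informally, Theorem \ref{main-formula} arises as follows. Each non-planar Cantor type provides a way to push a compactly-supported class off to infinity, and hence a null-homology of it. These null-homologies form a family over $|P_{np}|$, and the cycles in this family are the new classes.

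\subsection*{The Loch Ness monster surface.}

Some hypothesis on the discrete types is needed in Theorem \ref{main-formula}. For the one-ended surface $L$ of infinite genus the right-hand side of \eqref{eq:main} is contractible, whereas $\Map(L)$ has uncountable homology in every positive degree \cite{PW24b}. We do not determine this homology. We do show, by a different method, that the stable homology reappears here too.

\begin{athm}
\label{main-LochNess}
For every $k \geq 0$, the group $H_{k+1}(\Map(L);\bZ)$ contains a direct sum of continuum many copies of $H_k(\Map_c(L);\bZ)$.
\end{athm}

Each copy is embedded by a cross product with a class of degree one. So although the dual Miller--Morita--Mumford classes vanish in the rational homology of $\Map(L)$ by \cite[Theorem A]{PW25}, these products do not. Since the stable homology has torsion of every prime order \cite{Gal04}, so does the homology of $\Map(L)$.

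\subsection*{Related work.}

Certain countable, asymptotically rigid subgroups of big mapping class groups are known to have the unshifted stable homology \cite{FK09,ABFPW24}. The use of germs to study discrete groups of diffeomorphisms goes back to Segal \cite{Seg78} and McDuff \cite{McD80}. Our spectra of germs are simplicial versions of the spectra attached to Higman--Thompson groups by Szymik and Wahl \cite{SW19} and to ample groupoids by Li \cite{Li25}; excision for spectra of the latter kind is also used in \cite{CL26}. The way in which two acyclic groups combine to give a delooping is analogous to Wagoner's delooping of algebraic $K$-theory \cite{Wag72}. The splitting of \eqref{eq:main} into two factors parallels that of B\"odigheimer and Tillmann \cite{BT01} for finite-type surfaces.

\subsection*{Outline.}

Background on ends is given in \S\ref{s:surfaces} and on homotopy theory in \S\ref{s:prelim}. The three parts of Theorem \ref{main-general} are proven in \S\ref{s:germs}, \S\ref{s:excision} and \S\ref{s:completion} respectively. In \S\ref{s:local} we calculate the contribution of a single type, and in \S\ref{s:assembly} we deduce Theorems \ref{main-example}, \ref{main-formula} and \ref{main-realisation} and Corollary \ref{main-corollary}. Theorem \ref{main-LochNess} is proven in \S\ref{s:LochNess}, which is independent of \S\ref{s:prelim}--\S\ref{s:assembly}.

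\section{Infinite-type surfaces and their types of ends}
\label{s:surfaces}

\subsection{Surfaces.}

Our surfaces are oriented and second countable, with finitely many components and compact boundary. Homeomorphisms preserve orientation and subsurfaces are closed subsets. A surface is \emph{one-holed} if it is connected and its boundary is one circle. We regard $\Homeo_\partial(W)$ as a simplicial group by taking its singular complex. If $W$ is connected and of infinite type, its path-components are weakly contractible \cite{Yag00}, so $B\Homeo_\partial(W)$ is the classifying space of the discrete group $\Map(W) = \pi_0\Homeo_\partial(W)$.

By the classification of surfaces \cite{Ric63}, if two connected surfaces have the same genus and the same number of boundary circles, then every isomorphism of their end-spaces is induced by a homeomorphism.

A \emph{neighbourhood of infinity} in $W$ is a subsurface $N \subseteq \mathrm{int}(W)$ such that $W \sm \mathrm{int}(N)$ is compact. Every surface has a \emph{standard sequence} $N_0 \supseteq N_1 \supseteq \cdots$ of neighbourhoods of infinity, meaning that $N_{i+1} \subseteq \mathrm{int}(N_i)$, that $\bigcap_i N_i = \varnothing$ and that each component of each $N_i$ is one-holed and non-compact. If all ends of $W$ are planar, we may take the $N_i$ to have genus zero, and the Freudenthal compactification $\overline{W} = W \cup \Ends(W)$ is a compact surface.

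\subsection{Cantor types.}

Fix a connected surface $S$ of infinite genus, with poset of types $P$. For an open subset $O \subseteq P$, an \emph{$O$-surface} is a surface all of whose ends have type in $O$. The $\varnothing$-surfaces are thus the compact ones. The end-space of any $P$-surface is locally isomorphic to that of $S$, so its ends with type in $O$ form an open set.

Open subsets of $P$ are downward closed. If $t$ is stable, the types occurring in a stable neighbourhood are exactly those in $P_{\leq t}$, so $P_{\leq t}$ is open. Hence, when $S$ is stable, the open subsets of $P$ are precisely the downward closed ones.

The following absorption property is standard (compare \cite[\S 4]{MR23}); we include its short proof.

\begin{lem}
\label{lem:absorb}
Let $t$ be a stable Cantor type and let $U,V$ be end-spaces of $P$-surfaces. If $U$ contains an end of type $t$ and all types in $V$ are at most $t$, then $U \sqcup V \cong U$.
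\end{lem}
\begin{proof}
We may partition $V$ into finitely many clopen sets, each isomorphic to a clopen subset of a stable neighbourhood of an end of type $t$. Treating them one at a time, we may assume that $V$ itself is such a set. Choose ends $x_i \to x$ of type $t$ in $U$, all distinct, and pairwise disjoint neighbourhoods of the $x_i$ that miss $x$ and whose diameters tend to zero. The $i$th neighbourhood contains a clopen copy $V_i$ of $V$. The map that shifts $V \to V_1 \to V_2 \to \cdots$ and fixes all other points is an isomorphism $U \sqcup V \to U$.
\end{proof}

It follows that any two end-spaces $U,U'$ whose set of types is $P_{\leq t}$ are isomorphic, since $U \cong U \sqcup U' \cong U'$. Let $B_t$ be the one-holed surface with this end-space, taken to have genus zero if $t$ is planar.

\begin{prop}
\label{prop:acyclic}
If $t$ is a stable Cantor type, then $\Map(B_t)$ is acyclic.
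\end{prop}
\begin{proof}
By \cite[Theorem C]{PW24a}, for any connected $Z$ without boundary, the complement of an open disc in $\Tr(Z)$ has acyclic mapping class group. It therefore suffices to identify the end-space $U$ of $B_t$ with that of $\Tr(Z)$, where $Z$ is $B_t$ capped with a disc.

Give $U$ a metric of diameter at most $1$ and set $U_\varnothing = U$. Recursively, for each binary word $w$, choose a clopen partition $U_w = V_w \sqcup U_{w0} \sqcup U_{w1}$ in which each part contains an end of type $t$ and the last two parts have diameter at most $2^{-|w|-1}$. Then each $V_w$ is isomorphic to $U$. Send $V_w$ to the ends of the copy of $Z$ at the vertex $w$, and send the intersection of the $U_w$ along a branch of the tree to the end defined by that branch. This is the required isomorphism.
\end{proof}

\section{Preliminaries on cobordisms and group completion}
\label{s:prelim}

All fibres, cofibres and colimits of spaces and spectra are meant in the homotopical sense. A map is acyclic exactly when its fibres have the integral homology of a point \cite{HH79}. We use the following standard properties.
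\begin{itemize}[nosep]
\item Composites and pullbacks of acyclic maps are acyclic.
\item A map of spaces over a common base is acyclic if it is acyclic on each fibre.
\item If $X_\bullet \to Y$ is an augmented semi-simplicial space and each $X_n \to Y$ is acyclic, then $|X_\bullet| \to Y$ is acyclic.
\item A homology equivalence is acyclic if the components of its target are simply-connected.
\end{itemize}

Let $\Cob$ be the oriented two-dimensional cobordism category, regarded as a symmetric monoidal $\infty$-category under disjoint union. Its objects are closed oriented $1$-manifolds, and
\[
\Cob(M,M') \simeq \coprod_K B\Homeo_\partial(K),
\]
where $K$ runs over the homeomorphism classes, relative to the boundary, of compact cobordisms from $M$ to $M'$. Concretely, its space of $n$-simplices classifies compact surfaces cut into $n$ consecutive cobordisms, and identities are supplied by cylinders as usual. It is equivalent to the smooth version, because diffeomorphism and homeomorphism groups are weakly equivalent in dimensions at most two.

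Write $\Path(M,M')$ for the space of paths from $M$ to $M'$ in the classifying space $B\Cob$. Since $\pi_{-1}MTSO(2) = 0$, we have $\Omega^{\infty-1}MTSO(2) = \Omega^\infty\Sigma\MT$.

\begin{thm}[\cite{Har85,MW07,GMTW09,Ngu17}]
\label{thm:MW}
There is an equivalence of infinite loop spaces $B\Cob \simeq \Omega^\infty \Sigma\MT$. Moreover, for all $M$ and $M'$:
\begin{enumerate}[nosep,label=\textup{(\arabic*)}]
\item\label{MW-1} The components of $\Path(M,M')$ are simply-connected and form a torsor over $\pi_0\MT \cong \bZ$. Adding a handle to a cobordism changes the component of its path by a fixed generator.
\item\label{MW-2} If $K$ is a connected cobordism of genus $g$, the canonical map from $B\Homeo_\partial(K)$ to the corresponding component of $\Path(M,M')$ is an isomorphism on homology in a range of degrees that depends only on $g$ and tends to infinity with $g$.
\end{enumerate}
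\end{thm}

We also need the following special case of the group completion theorem. The group completion of an $E_\infty$-space is the infinite loop space of a connective spectrum, and the passage to this spectrum is left adjoint to $\Omega^\infty$.

\begin{thm}[\cite{MS76,RW13}]
\label{thm:GC}
Let $X$ be an $E_2$-space and let $x \in X$ satisfy $[x]+[y] = [x]$ for all $[y] \in \pi_0X$. Write $X_x$ for the component of $x$. Then the canonical map
\[
\colim \bigl( X_x \xrightarrow{+x} X_x \xrightarrow{+x} \cdots \bigr) \longrightarrow \Omega BX
\]
is acyclic.
\end{thm}

\section{Germs at infinity and the boundary map}
\label{s:germs}

In this section we prove Theorem \ref{main-general}\ref{general-1}. The idea is that a surface consists of a germ at infinity together with a compact filling of it, and that Theorem \ref{thm:MW} describes the space of fillings.

\begin{defn}
\label{def:germs}
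For surfaces $W$ and $W'$, a $k$-simplex of $\Germ(W,W')$ is represented by an orientation-preserving homeomorphism over $\Delta^k$ between open neighbourhoods of
\[
\Delta^k \times \Ends(W) \subseteq \Delta^k \times \overline{W} \qquad\text{and}\qquad \Delta^k \times \Ends(W') \subseteq \Delta^k \times \overline{W'},
\]
taking the first of these subsets onto the second. Two representatives are identified if they agree on a smaller neighbourhood. This defines a simplicial groupoid, symmetric monoidal under disjoint union. We call its objects \emph{germs} and write $\Germ(\xi)$ for the automorphism group of a germ $\xi$. For open $O \subseteq P$, let $\cG(O)$ be the classifying space of the groupoid of germs of $O$-surfaces. It is an $E_\infty$-space, with components $B\Germ(\xi)$.
\end{defn}

Since end-spaces are totally disconnected, each simplex induces a single isomorphism of end-spaces. Conversely, every isomorphism of end-spaces is induced by an isomorphism of germs: one modifies the two surfaces on compact sets so that the classification of surfaces applies. A germ $\xi$ with end-space $E$ may be restricted to any clopen $U \subseteq E$, and there is a canonical isomorphism $\xi \cong \xi|_U \sqcup \xi|_{E \sm U}$.

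\begin{lem}
\label{lem:Kan}
The homomorphism $\Homeo_\partial(W) \to \Germ(W)$ is a Kan fibration.
\end{lem}
\begin{proof}
A homomorphism of simplicial groups is a Kan fibration if its image contains the identity component. It therefore suffices to lift a simplex $(\varphi_s)_{s \in \Delta^k}$ whose initial vertex $\varphi_0$ is the identity. For a sufficiently late term $N_i$ of a standard sequence, it is represented by a family of closed embeddings $\varphi_s \colon N_i \to \mathrm{int}(W)$ with $\varphi_0$ the inclusion. Put $N = N_{i+1}$.

By the parametrised isotopy extension theorem \cite{EK71,Sie72}, there is a family of homeomorphisms $h_s$, compactly supported in $\mathrm{int}(W)$, with $h_s = \varphi_s$ near $\partial N$. The closed embedding $h_s^{-1}\varphi_s|_N$ is the identity near $\partial N$. It maps each component of $\mathrm{int}(N)$ to an open and closed subset of $W \sm \partial N$, and hence onto itself. So the maps given by $\varphi_s$ on $N$ and by $h_s$ elsewhere form the required lift.
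\end{proof}

\begin{construction}
For a closed $1$-manifold $M$, let $\cM_O(M) \simeq \coprod_V B\Homeo_\partial(V)$ be the classifying space of the simplicial groupoid of $O$-surfaces $V$ with boundary $M$. Gluing on compact cobordisms makes $\cM_O$ a functor from $\Cob$ to spaces. Let $\cN(O)$ be its $\infty$-category of elements, so that
\[
B\cN(O) \simeq \colim_{M \in \Cob} \cM_O(M).
\]
Concretely, the space of $n$-simplices of $\cN(O)$ classifies flags $V_0 \subseteq \cdots \subseteq V_n$ of $O$-surfaces, each a neighbourhood of infinity in the next. Such a flag has a single germ, and it determines $n$ consecutive compact cobordisms $V_j \sm \mathrm{int}(V_{j-1})$. Both assignments respect homeomorphisms and disjoint unions. We therefore obtain maps of $E_\infty$-spaces, natural in $O$,
\begin{equation}
\label{eq:span}
\cG(O) \xleftarrow{\ \gamma\ } B\cN(O) \longrightarrow B\Cob.
\end{equation}
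\end{construction}

The key to this section is the following description of the space of fillings of a germ.

\begin{prop}
\label{prop:fillings}
Let $\xi$ be the germ of an $O$-surface $W$ with standard sequence $(N_i)$. The maps $K \mapsto N_i \cup K$ induce an equivalence, natural in $M \in \Cob$,
\[
\colim_i \Cob(\partial N_i,M) \longrightarrow \mathrm{fib}_\xi \bigl( \cM_O(M) \to \cG(O) \bigr).
\]
\end{prop}
\begin{proof}
The sequence $\cdots \to N_1 \to N_0$ is a diagram in $\cN(O)$ lying over $\xi$. This gives the map and its naturality, by the Yoneda lemma.

Let $\cF$ be the simplicial groupoid whose objects are pairs $(V,\varphi)$, with $V$ an $O$-surface with boundary $M$ and $\varphi$ a vertex of $\Germ(W,V)$. Its morphisms are the families of homeomorphisms, relative to $M$, that carry one given germ to the other. By Lemma \ref{lem:Kan}, the fibre in question is $B\cF$.

Define $\cF_i$ in the same way, with $\varphi$ replaced by an embedding of $N_i$ as a neighbourhood of infinity in $V$. Since $\Delta^k$ is compact, every neighbourhood of $\Delta^k \times \Ends(W)$ contains some $\Delta^k \times N_i$, so $\cF = \colim_i \cF_i$. Finally, deleting the interior of $N_i$ is an equivalence from $\cF_i$ to the simplicial groupoid of compact cobordisms from $\partial N_i$ to $M$.
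\end{proof}

\begin{cor}
\label{cor:gamma}
The map $\gamma$ in \eqref{eq:span} is an equivalence.
\end{cor}
\begin{proof}
Taking fibres commutes with colimits of spaces over a fixed base. So the fibre of $\gamma$ over $\xi$ is $\colim_i \colim_M \Cob(\partial N_i,M)$. This is contractible, since the colimit of a corepresentable functor is contractible.
\end{proof}

\begin{defn}
\label{def:spectra}
The \emph{boundary map} $\partial \colon \cG(O) \to B\Cob \simeq \Omega^\infty\Sigma\MT$ is obtained from \eqref{eq:span} by inverting $\gamma$. Let $\sG(O)$ be the connective spectrum of the $E_\infty$-space $\cG(O)$. The boundary map induces a map of spectra $\sG(O) \to \Sigma\MT$, and we define $\sK(O)$ to be its fibre.
\end{defn}

There is thus a cofibre sequence, natural in $O$,
\begin{equation}
\label{eq:cofibre}
\MT \longrightarrow \sK(O) \longrightarrow \sG(O).
\end{equation}
It shows that $\sK(O)$ is connective. As $\cG(\varnothing)$ is contractible, we have $\sK(\varnothing) = \MT$. All of these objects depend only on the set of types $O$, and not otherwise on $S$.

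\begin{proof}[Proof of Theorem \ref{main-general}\ref{general-1}]
Put $M = \partial S$. The space $B\Map(S)$ is a component of $\cM_P(M)$, which is the fibre of $\cN(P) \to \Cob$ over $M$. We therefore have a commutative square
\[
\begin{tikzcd}
B\Map(S) \ar[r] \ar[d] & \{M\} \ar[d] \\
B\Germ(S) \ar[r,"\partial"] & B\Cob,
\end{tikzcd}
\]
and it suffices to show that the induced map of vertical fibres is acyclic.

Let $(N_i)$ be a standard sequence for $S$. Since $S$ has infinite genus, a surface $N_i \cup K$ with boundary $M$ is homeomorphic to $S$ if and only if it is connected. Since the components of $N_i$ are one-holed, this holds if and only if $K$ is connected. By Proposition \ref{prop:fillings}, the map of vertical fibres is therefore the colimit over $i$ of the canonical maps
\[
\coprod_{g \geq 0} B\Homeo_\partial(K_{i,g}) \longrightarrow \Path(\partial N_i,M),
\]
where $K_{i,g}$ is the connected cobordism of genus $g$ from $\partial N_i$ to $M$.

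On the right, the transition maps are equivalences. On the left, the transition from $i$ to $j$ increases $g$ by the genus of $N_i \sm \mathrm{int}(N_j)$, which tends to infinity with $j$. In the colimit we thus have a bijection on components by Theorem \ref{thm:MW}\ref{MW-1}, and a homology equivalence on each component by Theorem \ref{thm:MW}\ref{MW-2}. The components of the target are simply-connected, so the map is acyclic.
\end{proof}

\section{Excision}
\label{s:excision}

In this section we prove Theorem \ref{main-general}\ref{general-2} and deduce that, for a stable surface, $\sK(P)$ is assembled from the spectra $\sK(P_{\leq t})$.

\begin{proof}[Proof of Theorem \ref{main-general}\ref{general-2}]
By \eqref{eq:cofibre}, it suffices to prove the statements about unions for $\sG$. Passing to the associated spectrum preserves colimits, so it suffices to prove them for the $E_\infty$-spaces $\cG(O)$. If $O$ is a directed union of open sets $O_\alpha$, every $O$-surface is an $O_\alpha$-surface for some $\alpha$, since its end-space is compact. Hence $\cG(O)$ is the directed union of the $\cG(O_\alpha)$.

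Now let $O = O_1 \cup O_2$. The pushout of $E_\infty$-spaces is the realisation of the two-sided bar construction, whose space of $n$-simplices is
\[
\cG(O_1) \times \cG(O_1 \cap O_2)^n \times \cG(O_2).
\]
This maps to $\cG(O)$ by disjoint union. Fix a germ $\xi$ in $\cG(O)$ with end-space $E$, and let $E_j \subseteq E$ be the open set of ends with type in $O_j$.

The subgroup of $\Germ(\xi)$ preserving each part of a finite clopen partition of $E$ is a union of path-components, and it is the product of the germ groups of the parts. So the fibre over $\xi$ of the space of $n$-simplices is the discrete set of clopen partitions $E = U_0 \sqcup \cdots \sqcup U_{n+1}$, with possibly empty parts, such that
\[
U_0 \subseteq E_1, \qquad U_1,\ldots,U_n \subseteq E_1 \cap E_2, \qquad U_{n+1} \subseteq E_2.
\]
Passing to the partial unions $U_0 \cup \cdots \cup U_j$ identifies this simplicial set with the nerve of the poset of clopen sets $V$ such that $E \sm E_2 \subseteq V \subseteq E_1$. This poset is non-empty, because $E$ is zero-dimensional and $E \sm E_2$ is a compact subset of the open set $E_1$. It is closed under finite intersections, so its nerve is contractible. Hence the map from the pushout to $\cG(O)$ has contractible fibres.
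\end{proof}

For $O \subseteq P$, write $O_+$ for the poset $O$ with a least element $0$ adjoined, and set $P_{\leq 0} = \varnothing$.

\begin{prop}
\label{prop:colimit}
If $S$ is stable, the natural map $\colim_{t \in P_+} \sK(P_{\leq t}) \to \sK(P)$ is an equivalence.
\end{prop}
\begin{proof}
For open $O \subseteq P$, put $\sK'(O) = \colim_{t \in O_+}\sK(P_{\leq t})$. Open sets are downward closed, so a finite chain in $(O_1 \cup O_2)_+$ lies in $(O_1)_+$ or in $(O_2)_+$. It follows that $\sK'$ has the same pushout property as $\sK$, and it clearly commutes with directed unions. Both properties pass to the cofibre $C(O)$ of $\sK'(O) \to \sK(O)$. If $O = P_{\leq t}$ with $t \in P_+$, then $O_+$ has a greatest element, so $C(O) \simeq 0$.

Every $C(O)$ is connective. Suppose that every $C(O)$ is $n$-connective. For any open $O$ and any $t \in P$ there is a cofibre sequence
\[
C(O) \longrightarrow C(O \cup P_{\leq t}) \longrightarrow \Sigma C(O \cap P_{\leq t}),
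\]
whose last term is $(n+1)$-connective. By induction on $r$, the spectrum $C(P_{\leq t_1} \cup \cdots \cup P_{\leq t_r})$ is then $(n+1)$-connective. Taking directed unions, so is every $C(O)$. Thus $C(P)$ is $n$-connective for all $n$, and so it vanishes.
\end{proof}

\section{Group completion of germs}
\label{s:completion}

In this section we prove Theorem \ref{main-general}\ref{general-3}. Under its hypothesis, compactness of $\Ends(S)$ gives distinct stable Cantor types $t_1,\ldots,t_r$ with $P = P_{\leq t_1} \cup \cdots \cup P_{\leq t_r}$.

\begin{prop}
\label{prop:completion}
In this situation, the canonical map $B\Germ(S) \to \Omega^\infty\sG(P)$ is acyclic.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main-general}\ref{general-3} assuming Proposition \ref{prop:completion}]
The boundary map factors as
\[
B\Germ(S) \longrightarrow \Omega^\infty\sG(P) \longrightarrow \Omega^\infty\Sigma\MT.
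\]
So its fibre maps to $\Omega^\infty\sK(P)$ by a pullback of the map of Proposition \ref{prop:completion}. We compose this acyclic map with that of Theorem \ref{main-general}\ref{general-1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:completion}]
Write $\xi$ for the germ of $S$, and put $E = \Ends(S)$ and $G = \Germ(\xi)$. Call a germ of a $P$-surface, or a clopen subset of $E$, \emph{full} if it contains ends of all of the types $t_1,\ldots,t_r$. The end-space of any $P$-surface has a finite clopen partition in which the types of each part lie in a single $P_{\leq t_i}$. Lemma \ref{lem:absorb} thus gives $\eta \sqcup \eta' \cong \eta$ whenever $\eta$ is full. In particular, all full germs are isomorphic to $\xi$, and Theorem \ref{thm:GC} applies to $\xi \in \cG(P)$.

\emph{Step 1.} For a finite set $F \subset E$, let $G_F \subseteq G$ consist of the simplices that restrict to the identity on some clopen neighbourhood of $F$. We claim that, if $F$ contains an end of each type $t_i$, then the composite
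\begin{equation}
\label{eq:stabiliser}
BG_F \longrightarrow BG \longrightarrow \Omega^\infty\sG(P)
\end{equation}
is acyclic. Since the $t_i$ are Cantor types, $F$ has a basis of clopen neighbourhoods $U_0 \supseteq U_1 \supseteq \cdots$ such that $E \sm U_0$ and all $U_j \sm U_{j+1}$ are full. Now $G_F$ is the increasing union of the groups $\Germ(\xi|_{E \sm U_j})$, and the inclusions are given by disjoint union with $\xi|_{U_j \sm U_{j+1}} \cong \xi$. Hence $BG_F$ is the colimit in Theorem \ref{thm:GC}. On its $j$th stage, \eqref{eq:stabiliser} is the group completion map translated by $[\xi|_{U_j}] = [\xi|_{U_0}] - [\xi|_{U_0 \sm U_j}]$. So \eqref{eq:stabiliser} is the map of Theorem \ref{thm:GC} translated by $[\xi|_{U_0}]$, which proves the claim.

\emph{Step 2.} We now resolve $BG$ by spaces of this form. Fix $F = \{x_1,\ldots,x_r\}$ with $x_i$ of type $t_i$. Let $X_n \subseteq (G/G_F)^{n+1}$ be the simplicial subset of tuples $(g_0G_F,\ldots,g_nG_F)$ for which the sets $g_jF \subset E$ are pairwise disjoint. Deleting entries makes $X_\bullet$ a semi-simplicial object in simplicial $G$-sets.

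The action of $G$ on $X_n$ is transitive in each simplicial degree. Indeed, given tuples represented by $(g_j)$ and $(h_j)$, choose a clopen neighbourhood $U$ of $F$ so small that the sets $g_jU$ are pairwise disjoint with full complement, and likewise the sets $h_jU$. Define $g$ to be $h_jg_j^{-1}$ on $g_jU$, and to be a constant family of isomorphisms between the two full complements. Then $g$ carries the first tuple to the second.

There are infinitely many ends of each type $t_i$. So, extending local isomorphisms in the same way, we can find a vertex $g$ of $G$ such that $gF$ avoids any given finite set. This has two consequences. First, $X_n$ is non-empty, so $X_n \cong G/G_{F_n}$ with $F_n$ a union of $n+1$ translates of $F$. Second, in each fixed simplicial degree, every finite subcomplex of the semi-simplicial set $X_\bullet$ lies in a cone. Hence $|X_\bullet|$ is contractible.

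Taking homotopy orbits, $BG$ is the realisation of a semi-simplicial space over $BG$ whose $n$th term is $BG_{F_n}$. By Step 1 each term maps acyclically to $\Omega^\infty\sG(P)$, and therefore so does $BG$.
\end{proof}

\section{The contribution of a single type}
\label{s:local}

We now calculate $\sK(P_{\leq t})$ when $t$ is a stable Cantor type or the type of a puncture.

\subsection{Non-planar types.}

\begin{prop}
\label{prop:nonplanar}
If $t$ is a non-planar stable Cantor type, then $\sK(P_{\leq t}) \simeq 0$.
\end{prop}
\begin{proof}
The surface $B_t$ has infinite genus and its set of types is $P_{\leq t}$. Theorem \ref{main-general}\ref{general-3} gives an acyclic map $B\Map(B_t) \to \Omega^\infty\sK(P_{\leq t})$. By Proposition \ref{prop:acyclic} the target has the homology of a point. Being a loop space, it is contractible. Since $\sK(P_{\leq t})$ is connective, the result follows.
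\end{proof}

\subsection{Planar types.}

Write $P_{pl} = P \sm P_{np}$ for the open set of planar types.

\begin{lem}
\label{lem:retraction}
The boundary map $\sG(P_{pl}) \to \Sigma\MT$ is null-homotopic. Hence the first map in \eqref{eq:cofibre} has a retraction $\rho \colon \sK(P_{pl}) \to \MT$.
\end{lem}
\begin{proof}
Filling in the ends, $V \mapsto \overline{V}$, is a symmetric monoidal functor $\cN(P_{pl}) \to \cN(\varnothing)$ over $\Cob$. So the boundary map factors, as a map of $E_\infty$-spaces, through $B\cN(\varnothing) \simeq *$.
\end{proof}

\begin{lem}
\label{lem:puncture}
We have $\Germ(\bR^2) \simeq SO(2)$ and $\sG(\{p\}) \simeq \CP$.
\end{lem}
\begin{proof}
The homomorphism $\Homeo(\bR^2) \to \Germ(\bR^2)$ is surjective on vertices by the Schoenflies theorem, and it is a fibration by Lemma \ref{lem:Kan}. Its kernel is contractible by the Alexander trick, and $\Homeo(\bR^2) \simeq SO(2)$ by Kneser's theorem. This proves the first statement. It follows that $\cG(\{p\}) = \coprod_n B(\Germ(\bR^2) \wr \mathfrak{S}_n)$ is the free $E_\infty$-space on $BSO(2)$, whose spectrum is $\Sigma^\infty BSO(2)_+$.
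\end{proof}

For a planar Cantor type the surface $B_t$ has genus zero, so Theorem \ref{main-general} does not apply to it. Instead we repeat the argument of Corollary \ref{cor:gamma} with cobordisms of genus zero.

\begin{prop}
\label{prop:planar}
If $t$ is a planar stable Cantor type, then $\sG(P_{\leq t}) \simeq 0$. Hence $\rho$ restricts to an equivalence $\sK(P_{\leq t}) \to \MT$.
\end{prop}
\begin{proof}
Put $O = P_{\leq t}$. Let $\cD \subset \Cob$ be the subcategory of cobordisms in which each component has genus zero and exactly one outgoing circle. Filling circles with discs identifies $\cD$ with the $\infty$-category of finite disjoint unions of oriented discs and embeddings. This is the symmetric monoidal envelope of the framed little discs operad $fE_2$.

Let $\cA(M) \subseteq \cM_O(M)$ be the union of the path-components corresponding to surfaces whose components are all one-holed of genus zero. Then $\cA$ is a symmetric monoidal functor on $\cD$, so $A = \cA(\bS^1)$ is an $fE_2$-algebra. Taking germs is a map of $fE_2$-algebras $A \to \cG(O)$.

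We claim that this map exhibits $\cG(O)$ as the $E_\infty$-space freely generated by the $fE_2$-algebra $A$. By the formula for operadic left Kan extension \cite[\S 3.1.3]{Lur}, the underlying space of the latter is $\colim_{\cD}\cA$, so we must show that $\colim_\cD \cA \to \cG(O)$ is an equivalence. Given a germ $\xi$, choose a standard sequence $(N_i)$ of genus zero. A surface $N_i \cup K$ lies in $\cA(M)$ exactly when $K$ lies in $\cD$. By Proposition \ref{prop:fillings}, the fibre over $\xi$ is therefore $\colim_i \colim_{M \in \cD} \cD(\partial N_i,M)$. This is contractible, which proves the claim.

The product on $\pi_0A$ is boundary connected sum, and $B_t$ absorbs every element by Lemma \ref{lem:absorb}. By Theorem \ref{thm:GC} and Proposition \ref{prop:acyclic}, the loop space $\Omega BA$ has the homology of a point, so it is contractible. Hence the space of $E_2$-maps from $A$ to any group-like $E_2$-space is contractible.

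An $fE_2$-algebra is an $E_2$-algebra with a compatible action of $SO(2)$, and the space of maps of $fE_2$-algebras is the homotopy fixed point space of the space of $E_2$-maps (see \cite{SW03} and \cite[\S 5.4.2]{Lur}). For any spectrum $Y$ we thus have
\[
\mathrm{map}(\sG(O),Y) \simeq \mathrm{map}_{E_\infty}(\cG(O),\Omega^\infty Y) \simeq \mathrm{map}_{fE_2}(A,\Omega^\infty Y) \simeq \mathrm{map}_{E_2}(A,\Omega^\infty Y)^{hSO(2)} \simeq *.
\]
So $\sG(O) \simeq 0$. The last statement follows from \eqref{eq:cofibre}.
\end{proof}

\section{The formula and its consequences}
\label{s:assembly}

\subsection{Proof of the formula.}

We use two elementary constructions with diagrams of spectra on $P_+$. If $Q \subseteq P_+$ is upward closed and $Y$ is a spectrum, let $Y_Q$ be the diagram that is constant at $Y$ on $Q$ and zero elsewhere. It is the left Kan extension of the constant diagram on $Q$, so its colimit is $Y \wedge |Q|_+$. A diagram with value $Y$ at $t \in P$ and zero elsewhere is the cofibre of $Y_{P_{>t}} \to Y_{P_{\geq t}}$. Since $|P_{\geq t}|$ is contractible, its colimit is
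\begin{equation}
\label{eq:concentrated}
Y \wedge |P_{>t}|^\diamond.
\end{equation}
If instead $Q$ is downward closed, extension by zero from $Q$ is right Kan extension. A map into such an extension is therefore the same thing as a map of the restrictions to $Q$.

\begin{proof}[Proof of Theorem \ref{main-formula}]
Finitely many stable neighbourhoods cover $\Ends(S)$, so every type is less than or equal to a maximal one. No discrete type $t$ is maximal. For $t \neq p$ this is because $P_{>t}$ is non-empty by hypothesis, and for $t = p$ it is because infinitely many punctures must accumulate somewhere. So Theorem \ref{main-general}\ref{general-3} applies. By Proposition \ref{prop:colimit}, it remains to calculate the colimit of the diagram $D(t) = \sK(P_{\leq t})$ on $P_+$.

Let $D_1$ be the diagram that is constant at $\MT$ on the downward closed set $(P_{pl})_+$ and zero elsewhere. The retraction $\rho$ of Lemma \ref{lem:retraction} gives a map $D \to D_1$. If $S$ has punctures, let $D_2$ have value $\CP$ at $p$ and zero elsewhere. The second map in \eqref{eq:cofibre}, restricted to the downward closed set $\{0,p\}$, gives a map $D \to D_2$ by Lemma \ref{lem:puncture}. If $S$ has no punctures, let $D_2 = 0$. The resulting map
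\[
D \longrightarrow D_1 \oplus D_2
\]
is an equivalence at the following elements of $P_+$:
\begin{itemize}[nosep]
\item at $0$, where it is the identity of $\MT$;
\item at $p$, where it is the splitting of \eqref{eq:cofibre} given by $\rho$;
\item at each planar Cantor type, by Proposition \ref{prop:planar};
\item at each non-planar Cantor type, by Proposition \ref{prop:nonplanar}.
\end{itemize}
Its fibre is thus supported on the finite set of discrete types $t \neq p$. Removing minimal elements of the support one at a time, we see that the fibre is a finite extension of diagrams concentrated at single such types. By \eqref{eq:concentrated} and the hypothesis on $|P_{>t}|$, each of these has zero colimit. Hence $\sK(P) \simeq \colim D_1 \oplus \colim D_2$.

Now $D_1$ is the cofibre of $\MT_{P_{np}} \to \MT_{P_+}$ and $|P_+|$ is contractible, so $\colim D_1 \simeq \MT \wedge |P_{np}|^\diamond$. When there are punctures, $\colim D_2 \simeq \CP \wedge |P_{>p}|^\diamond$ by \eqref{eq:concentrated}.
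\end{proof}

\begin{prop}
\label{prop:finite-punctures}
Let $S'$ be a surface without punctures as in Theorem \ref{main-formula} and let $S$ be obtained from it by removing $n$ interior points. Then there is an acyclic map
\[
B\Map(S) \longrightarrow \Omega^\infty(\MT \wedge |P_{np}|^\diamond) \times B(SO(2) \wr \mathfrak{S}_n).
\]
\end{prop}
\begin{proof}
We have $\Germ(S) = \Germ(S') \times (\Germ(\bR^2) \wr \mathfrak{S}_n)$. The boundary map is additive, and it is null-homotopic on the second factor by Lemma \ref{lem:retraction}. By Lemma \ref{lem:puncture}, its fibre is therefore the product of the corresponding fibre for $S'$ with $B(SO(2) \wr \mathfrak{S}_n)$. The fibre for $S'$ maps acyclically to $\Omega^\infty(\MT \wedge |P_{np}|^\diamond)$ by the proofs of Theorems \ref{main-general}\ref{general-3} and \ref{main-formula}. Now apply Theorem \ref{main-general}\ref{general-1} to $S$.
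\end{proof}

\begin{proof}[Proof of Corollary \ref{main-corollary}]
The spectra $\MT$ and $\CP$ are connective with $\pi_0 \cong \bZ$. Their rational homotopy groups are $\bQ$ in each even degree $2i \geq 0$ and zero otherwise. So $\pi_*\sK(P) \otimes \bQ$ consists of one copy of $V_j \otimes \bQ$ in each degree $2i+j+1$. The rational homology of a connected infinite loop space is free graded-commutative on its rational homotopy, and the dual statement holds for cohomology when the rational homotopy is of finite type. This proves (1).

By the Hurewicz theorem, $\sK(P)$ vanishes if all $V_j$ do. Otherwise its first non-zero homotopy group is the first non-zero $V_j$, in degree $j+1$. Applying the Hurewicz theorem to $\Omega^\infty\sK(P)$ proves (2).
\end{proof}

\subsection{Examples.}

The ends of $\Tr(Z)$ defined by the branches of the tree all have the same type, which we call its \emph{top type}. The ends lying beyond any vertex form a copy of the whole end-space. So the top type is a stable Cantor type, and the types less than or equal to it are the top type itself and the types of $Z$.

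\begin{proof}[Proof of Theorem \ref{main-example}]
Let $a$ and $b$ be the top types of $\Tr(T^2)$ and $\Tr(T^2 \sm pt)$. They are distinct, since only $b$ is accumulated by punctures. Thus $P = \{a,b,p\}$, and the only strict relation is $p < b$. So $|P_{np}|^\diamond = \bS^1$ and $|P_{>p}|^\diamond$ is contractible. The result follows from Theorem \ref{main-formula} and Corollary \ref{main-corollary}.
\end{proof}

The other entries of Table \ref{tab:examples} are obtained in the same way. To realise an arbitrary finite poset as $P_{np}$, we use countable planar end-spaces as labels that tell the non-planar types apart.

\begin{proof}[Proof of Theorem \ref{main-realisation}]
List the elements of the face poset $Q$ of $X$ as $q_1,\ldots,q_n$, in such a way that $q_j < q_i$ implies $j<i$. Set $R_0 = \bS^2$ and define recursively
\[
R_i = \Tr\bigl( R_{i-1} \,\#\, (\bS^2 \sm [0,\omega^i]) \bigr), \qquad S_i = \Tr\Bigl( T^2 \,\#\, R_i \,\#\, \mathop{\#}_{q_j < q_i} S_j \Bigr),
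\]
where $[0,\omega^i]$ is the closed ordinal interval. Let $S = S_1 \# \cdots \# S_n$. Write $v_i$ and $t_i$ for the top types of $R_i$ and $S_i$, and $w_k$ for the planar type of the last point of $[0,\omega^k]$, so that $w_0 = p$.

The types of $S$ are the discrete types $w_0,\ldots,w_n$, the planar Cantor types $v_i$ and the non-planar Cantor types $t_i$. All of them are stable. The planar types occurring in $R_i$ are $w_0,\ldots,w_i,v_1,\ldots,v_i$, and the same is true of $S_i$. In particular $i$ is the largest $k$ with $w_k \leq v_i$, and also the largest $k$ with $w_k \leq t_i$, so the listed types are distinct. We have $t_j \leq t_i$ exactly when $q_j \leq q_i$. Hence $P_{np} \cong Q$ and $|P_{np}| \cong X$.

Define $r \colon P \to P$ to send $t_i$ to $v_i$ and to fix the planar types. By the previous paragraph, $r$ is order-preserving, satisfies $r \leq \mathrm{id}$ and preserves each $P_{>w_k}$. So $|P_{>w_k}|$ deformation retracts onto the realisation of its planar part. That part has the greatest element $v_n$, so $|P_{>w_k}|$ is contractible for $0 \leq k \leq n$. Theorem \ref{main-formula} thus applies, and the second factor in \eqref{eq:main} is contractible. For the last statement of the theorem, take $X = \bS^{k-1}$.
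\end{proof}

\section{Stable classes on the Loch Ness monster surface}
\label{s:LochNess}

In this section we prove Theorem \ref{main-LochNess}. We construct a $1$-cocycle on $\Map(L)$ whose values are formal sums of separating curves. Capping with it carries a homology class into the stabilisers of these curves, where the stable homology can be detected.

\begin{rem}
The idea of adding a puncture and measuring twisting around separating curves is due to Domat and Dickmann \cite{Dom22}, who used it to construct quasimorphisms. Our functions are of the same counting type as those of Brooks \cite{Bro81}. To obtain an exact cocycle with integer coefficients, we use many of them at once and show that only boundedly many can fail on any one triangle.
\end{rem}

Let $L^*$ be $L$ with one puncture. For $g \geq 1$, let $\bY$ be the set of isotopy classes of curves in $L^*$ that bound a once-punctured finite-type subsurface of genus $g$. We write $T_\alpha$ for the Dehn twist around $\alpha$.

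\begin{lem}
\label{lem:counting}
Let $\alpha,\beta \in \bY$ be distinct and let $N$ be odd. There are an element $f \in \langle T_\alpha,T_\beta \rangle$ and $\Map(L^*)$-equivariant, antisymmetric functions $c_1,\ldots,c_N \colon \bY \times \bY \to \bZ[\bY]$ such that:
\begin{enumerate}[nosep,label=\textup{(\arabic*)}]
\item\label{counting-1} for any $X,Y,Z \in \bY$, we have $c_j(X,Z) = c_j(X,Y) + c_j(Y,Z)$ for all but at most nine values of $j$;
\item\label{counting-2} each $c_j(\beta,f\beta)$ is a single curve, which lies in the $\langle T_\alpha,T_\beta \rangle$-orbit of $\alpha$ or of $\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
Two disjoint curves of this kind cobound an annulus, so distinct elements of $\bY$ intersect. Their annular subsurface projections therefore satisfy the projection axioms of \cite{BBF15}; see \cite[\S 3.4]{Dom22}. By \cite[Theorem 4.1]{BBFS19}, the projection distances may be changed by a bounded amount to obtain invariant functions $d_U(X,Z)$, for $X,Z \neq U$, that are symmetric, satisfy the triangle inequality and have the following properties for some constant $\theta$.
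\begin{enumerate}[nosep,label=\textup{(\alph*)}]
\item\label{proj-a} We have $d_U(X,X) \leq \theta$. For fixed $X,Z$, only finitely many $U$ have $d_U(X,Z) > \theta$.
\item\label{proj-b} If $d_U(X,Z) > \theta$, then $d_Z(X,-) = d_Z(U,-)$.
\end{enumerate}
By \cite[Lemma 2.2, Proposition 2.3 and Lemma 2.4]{BBFS19}, these imply:
\begin{enumerate}[nosep,label=\textup{(\alph*)},start=3]
\item\label{proj-c} The set $\bY(X,Z)$ of all $U$ with $d_U(X,Z) > 2\theta$ has a total order in which $U<U'$ implies $d_{U'}(U,-) = d_{U'}(X,-)$ and $d_U(U',-) = d_U(Z,-)$.
\item\label{proj-d} If $V_0,\ldots,V_{N+1}$ has distinct consecutive terms and $d_{V_j}(V_{j-1},V_{j+1}) > 2\theta$ for $1 \leq j \leq N$, then its terms are all distinct and $d_{V_j}(V_0,V_{N+1}) = d_{V_j}(V_{j-1},V_{j+1})$.
\end{enumerate}
The annular curve graph of $U$ is uniformly quasi-isometric to a line, which is oriented by the action of $T_U$. When $d_U(X,Z)$ is large, this gives an invariant sign $\varepsilon_U(X,Z) = -\varepsilon_U(Z,X)$. For a large integer $m$, define
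\[
c_j(X,Z) = \sum \varepsilon_U(X,Z) \, U,
\]
where the sum is over all $U \neq X,Z$ with $|d_U(X,Z) - jm| < m/3$.

We prove \ref{counting-1}, for which we may assume that $X,Y,Z$ are distinct. Call $U \notin \{X,Y,Z\}$ \emph{good} if two of the functions $d_U(X,-)$, $d_U(Y,-)$ and $d_U(Z,-)$ coincide. In that case two sides of the triangle have the same $d_U$-length and the third has $d_U$-length at most $\theta$. For large $m$, it follows that $U$ has the same coefficient on both sides of the equation in \ref{counting-1}, for every $j$.

Suppose that $U_1<U_2<U_3$ lie in $\bY(X,Z) \sm \{Y\}$. One of $d_{U_2}(X,Y)$ and $d_{U_2}(Y,Z)$ exceeds $\theta$. In the first case $d_{U_2}(U_1,Y) > \theta$ by \ref{proj-c}. Then $d_{U_1}(Y,-) = d_{U_1}(U_2,-) = d_{U_1}(Z,-)$ by \ref{proj-b} and \ref{proj-c}, so $U_1$ is good. In the second case $U_3$ is good, by symmetry. Hence at most three elements of $\bY(X,Z)$ are not good, counting $Y$ itself. Each of them occurs in $c_j(X,Z)$ for at most one $j$. The same holds for the other two sides, which proves \ref{counting-1}.

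For \ref{counting-2}, let $\gamma_j$ be $\alpha$ for odd $j$ and $\beta$ for even $j$. Put
\[
u_j = T_{\gamma_1}^{m} T_{\gamma_2}^{2m} \cdots T_{\gamma_j}^{jm}, \qquad V_j = u_j\gamma_j, \qquad f = u_N,
\]
so that $V_0 = \beta$ and $V_{N+1} = f\beta$. By \ref{proj-d} and invariance,
\[
d_{V_j}(\beta,f\beta) = d_{V_j}(V_{j-1},V_{j+1}) = d_{\gamma_j}(\gamma_{j-1},T_{\gamma_j}^{jm}\gamma_{j-1}),
\]
which differs from $jm$ by a bounded amount. The corresponding sign is positive, by \ref{proj-c}. Each pair $\{V_j,V_{j+1}\}$ is a translate of $\{\alpha,\beta\}$. So any curve $U$ other than the $V_j$ satisfies $d_U(\beta,f\beta) \leq (N+1)\sup_{U'} d_{U'}(\alpha,\beta)$. This bound is finite by \ref{proj-a} and does not depend on $m$. For large $m$ we therefore have $c_j(\beta,f\beta) = V_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-LochNess}]
Write $L = A_0 \cup A_1 \cup \cdots$ as a chain of compact surfaces, where $A_0$ is a disc containing the puncture of $L^*$ and each later $A_n$ has genus three and two boundary circles. For $n \geq 1$ choose non-isotopic curves $\alpha_n,\beta_n \subset A_n$, each separating the two boundary circles of $A_n$ with genus one on the inner side. They bound subsurfaces of genus $g_n = 3n-2$. Lemma \ref{lem:counting}, with $N = 2n+1$, gives an element $f_n$ supported in $A_n$ and functions $c_{n,j}$ for $1 \leq j \leq 2n+1$.

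\emph{The cocycle.} Call a set of pairs $(n,j)$ \emph{thin} if the number of its elements with first entry $n$ is bounded independently of $n$. For abelian groups $H_n$, let $\Pi(H_n)$ be the quotient of $\prod_{(n,j)} H_n$ by the subgroup of families with thin support. Let $\Omega_n$ be the transitive $\Map(L)$-set of isotopy classes of curves in $L$ that bound a compact subsurface of genus $g_n$. For $h \in \Map(L^*)$, forgetting the puncture in the sums $c_{n,j}(\beta_n,h\beta_n)$ gives an element
\[
c(h) \in \Pi(\bZ[\Omega_n]).
\]
By Lemma \ref{lem:counting}\ref{counting-1} we have $c(hh') = c(h) + h\,c(h')$. If $h$ is supported on a finite-type subsurface, it fixes almost all $\beta_n$, so $c(h) = 0$. The kernel of $\Map(L^*) \twoheadrightarrow \Map(L)$ consists of point-pushing maps \cite[Theorem A.2]{Dom22}, which have such support and act trivially on the sets $\Omega_n$. Hence $c$ descends to a cocycle on $\Map(L)$.

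\emph{The detecting map.} Let $\Phi$ be the composite
\[
H_{k+1}(\Map(L)) \xrightarrow{c \cap -} H_k\bigl(\Map(L);\Pi(\bZ[\Omega_n])\bigr) \longrightarrow \Pi\bigl(H_k(\Map(L);\bZ[\Omega_n])\bigr) \longrightarrow \Pi\bigl(H_k(\Map(\Sigma_{g_n}))\bigr),
\]
where $\Sigma_g$ is the closed surface of genus $g$. The second map is defined because a chain is a finite sum. A cycle thus lifts to a family of chains that are cycles outside a thin set, and similarly for boundaries. The third map is Shapiro's isomorphism, followed by the map induced by the homomorphism from the stabiliser of a curve to $\Map(\Sigma_{g_n})$ that collapses the non-compact side. By homological stability \cite{Har85}, we may identify $H_k(\Map(\Sigma_{g_n}))$ with $H_k(\Map_c(L))$ for all large $n$.

\emph{The classes.} Let $J$ be an infinite set of positive integers. Represent $x \in H_k(\Map_c(L))$ by a class of $\Map(K)$, where $K = A_0 \cup \cdots \cup A_r$. The element $f = \prod_{n \in J,\, n>r} f_n$ commutes with $\Map(K)$, so we may form the cross product
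\[
\sigma_J(x) = x \times [f] \in H_{k+1}(\Map(L)).
\]
The groups $\Map(A_n)$ are perfect \cite[Theorem 5.1]{Kor02}, so increasing $r$ does not change this class. Hence $\sigma_J$ is a well-defined homomorphism.

The cocycle $c$ vanishes on $\Map(K)$, so $c \cap \sigma_J(x) = \pm\, x \otimes c(f)$, with a sign depending only on $k$. By Lemma \ref{lem:counting}\ref{counting-2}, for $n>r$, the $(n,j)$ entry of $c(f)$ is a single curve in $A_n$ enclosing $K$ if $n \in J$, and it is zero otherwise. Thus, for large $n$ and all $j$, the $(n,j)$ entry of $\Phi(\sigma_J(x))$ is $\pm x$ if $n \in J$ and zero otherwise.

Finally, choose continuum many infinite sets $J$ with pairwise finite intersections. Consider a finite sum $\sum_J \sigma_J(x_J)$ in which some $x_{J_0}$ is non-zero. Its image under $\Phi$ has all $2n+1$ entries equal to $\pm x_{J_0}$ for every large $n \in J_0$. Its support is therefore not thin, so the sum is non-zero. Hence $\bigoplus_J \sigma_J$ is injective.
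\end{proof}

\end{document}
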